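# Quasiconformal Jacobians and bi-Lipschitz parametrizations at critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the scaling invariant Besov spaces whose elements are logarithms of quasiconformal Jacobians up to a bounded error. The method also gives a bi-Lipschitz Reifenberg theorem that requires no summability over scales. It follows that graphs of $W^{2,n}$ functions on $\mathbb R^n$ are Lipschitz manifolds, and that Allard's theorem has a bi-Lipschitz conclusion when the mean curvature lies in $L^n$. Both statements were known for $n=2$. At the endpoint, we construct chord-arc surfaces with arbitrarily small constant that have no bi-Lipschitz parametrization. This answers a question of Semmes.

## 1. Introduction

### Previous results

Reimann [R] proved that quasiconformal maps $f$ of $\mathbb R^n$ act boundedly on BMO by composition, and that $\log J_f\in \mathrm{BMO}$. Koch, Koskela, Saksman and Soto [KKSS] studied the first statement on the scaling invariant Besov spaces $\dot B^{n/p}_{p,q}\subset\mathrm{BMO}$. For $n<p<\infty$ and $1<q<\infty$, it holds only when $q=p$.

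We study the converse of the second statement on the same scale. This is the *quasiconformal Jacobian problem* of David and Semmes [DS]: for which $u$ is $e^{nu}$ comparable to a quasiconformal Jacobian? Its geometric form asks which metric spaces are bi-Lipschitz equivalent to $\mathbb R^n$. The best results I know at critical regularity are the following.

* For $u$ in a critical Sobolev space, Bonk, Heinonen and Saksman [BHS1] obtained a quasiconformal map when $n=2$. For $n\ge3$ they obtained a necessary condition, the strong $A_\infty$ property, which Costea [C] extended to $\dot B^{n/p}_{p,p}$. In all dimensions, maps were constructed for logarithmic potentials of measures [BHS2, W]. The case $\nabla u\in L^n$, $n\geq3$, was not covered.
* Graphs of $W^{2,2}$ functions on $\mathbb R^2$ are Lipschitz manifolds (Toro [T1]; see also Müller and Šverák [MS]). Bi and Zhou [BZ] proved the corresponding Allard theorem for 2-varifolds. For $n\ge3$, bi-Hölder regularity was known; see [BZ].
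* Bi-Lipschitz Reifenberg theorems in all dimensions assume that flatness is summable, or square summable, over scales at every point [T2, DT, Me]. See [DV] for a recent list of parametrization criteria.
* Semmes [S] constructed $W^{1,p}$ parametrizations of chord-arc surfaces with small constant, and asked for bi-Lipschitz ones. Positive answers under extra hypotheses are in [T2, Me]. Bishop [B] found an $A_1$ weight that is not comparable to a quasiconformal Jacobian. He also found an Ahlfors regular, linearly locally connected surface in $\mathbb R^3$ that is not a bi-Lipschitz plane.

### New results

Throughout, $n\ge2$ and balls are closed unless stated otherwise. Points are *$r$-separated* if their mutual distances are at least $r$. Constants $C,c,\delta_0>0$ depend only on dimensions and exponents.

For a nonnegative function $a(x,r)$ of a point in a metric space and a radius, put
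$$a^*(j)=\sup\Big\{\min_{i\le j}a(x_i,r):\ r>0,\ x_1,\dots,x_j\ \text{ $r$-separated}\Big\},\qquad [a]=\sum_{j\ge1}\frac{a^*(j)}j .$$
Only balls of equal radius are compared. For any $p<\infty$,
$$\sum_i a(x_i,r)^p\le\delta^p\ \text{ for all $r$ and all $r$-separated families}\quad\Longrightarrow\quad [a]\le(p+1)\delta. \tag{1.1}$$
Let $\operatorname{osc}_u(x,r)$ be the mean of $|u-u_{B(x,r)}|$ over $B(x,r)$.

**Theorem A.** *If $u\in L^1_{\rm loc}(\mathbb R^n)$ is real valued and $\delta=[\operatorname{osc}_u]\le\delta_0$, there is a quasiconformal homeomorphism $f$ of $\mathbb R^n$ with*
$$|Df-e^uI|\le C\delta\, e^u\quad\text{a.e.}$$
*The summability condition is sharp. Suppose $a_j\ge j^{-1/(2n)}$ is nonincreasing and $\sum a_j/j=\infty$. Then there is $u$ with $\operatorname{osc}_u^*(j)\le a_j$ such that no weight $e^{ntu}$, $t>0$, is comparable to a quasiconformal Jacobian.*

**Corollary B.** *Let $0<p<\infty$.*

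1. *If $u$ has small norm in $\dot B^{n/p}_{p,\infty}(\mathbb R^n)$, then $e^{nu}$ is comparable to a quasiconformal Jacobian.*
2. *Let $u\in\dot B^{n/p}_{p,q}$ with $q<\infty$, or $u\in\dot F^{n/p}_{p,q}$ with $q\le\infty$; for example, let $\nabla u\in L^n$. For every $K>1$ there is a $K$-quasiconformal $f$ with $J_f\approx e^{nu}$. The constants depend only on $n,p,q,K$ and the norm of $u$.*

*Smallness cannot be dropped in (1). In $\dot B^0_{\infty,q}$, $q>1$, the conclusion fails even for small norm.*

The remaining spaces $\dot B^0_{\infty,q}$, $q\le1$, consist of bounded functions, so this settles the whole Besov scale. Part (1) includes logarithmic potentials of small measures.

In a metric space $X$, an *$\varepsilon$-chart* on $B(x,r)$ is a map $\Phi:B(x,r)\to\mathbb R^n$ such that $\Phi(x)=0$, distances change by at most $\varepsilon$, and the image comes within $\varepsilon$ of every vector of length at most $r$. Let $\alpha(x,r)$ be the infimum of $\varepsilon/r$ over such charts. Up to constants, this is the normalized pointed Gromov–Hausdorff distance to a Euclidean ball.

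**Theorem C.** *A nonempty complete metric space with $\delta=[\alpha]\le\delta_0$ is $(1+C\delta)$-bi-Lipschitz equivalent to $\mathbb R^n$.*

The hypothesis does not even force $\alpha(x,r)\to0$ as $r\to0$. A local version with a weaker hypothesis is Theorem 4.2. In the applications below, subsets of Euclidean space carry the Euclidean distance.

**Corollary D.** *Let $A:\mathbb R^n\to\mathbb R$ and $n<p<\infty$. If $\nabla A$ has norm $\delta\le\delta_0$ in $\dot B^{n/p}_{p,\infty}$, then the graph of $A$ is $(1+C\delta)$-bi-Lipschitz equivalent to $\mathbb R^n$. The graph of any $A\in W^{2,n}_{\rm loc}$ has local $(1+\eta)$-bi-Lipschitz charts for every $\eta>0$.*

**Theorem E.** *Let $n<N$, and let $v_n$ be the volume of the unit $n$-ball. There is $\kappa>0$ such that for each $\eta>0$ there are $\varepsilon,\rho>0$ with the following property. Suppose an integral $n$-varifold in the open unit ball $\mathbb B\subset\mathbb R^N$ has weight $\mu$, support $\Sigma\ni0$ and first variation $-H\mu$, with*
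$$\mu(\mathbb B)\le(1+\kappa)v_n,\qquad \|H\|_{L^n(\mu)}\le\varepsilon .$$
*Then there is a $(1+\eta)$-bi-Lipschitz map $F:\Sigma\cap B(0,\rho)\to\mathbb R^n$ with $F(0)=0$ whose image contains $B(0,\rho/2)$.*

Let $\Gamma$ be a hypersurface with unit normal $\nu$. Its *chord-arc constant* [S] is the least $\gamma$ such that, for each $B=\Gamma\cap B(x,r)$ with $x\in\Gamma$, the mean of $|\nu-\nu_B|$ over $B$ is at most $\gamma$, and $|\langle y-x,\nu_B\rangle|\le\gamma r$ for $y\in B$.

**Theorem F.** *For every $\delta>0$ there is a continuous, compactly supported $A:\mathbb R^n\to\mathbb R$ with $\nabla A\in\mathrm{VMO}$ and $\|\nabla A\|_{\rm BMO}\le\delta$, such that no ball of $\mathbb R^n$ has a bi-Lipschitz embedding into the graph of $A|_{B(0,1)}$. The graph of $A$ has chord-arc constant at most $C\delta$. Moreover, for every $L$, some $C_c^\infty$ function has a graph with chord-arc constant at most $C\delta$ that is not $L$-bi-Lipschitz equivalent to $\mathbb R^n$.*

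**Sources of ideas.** All the positive results come from Theorem 2.2, a nonlinear discrete relative of the circulation inequality $|\oint_\gamma\xi|\le C\,\mathrm{length}(\gamma)\|\nabla\xi\|_{L^n}$ of Bourgain, Brezis and Mironescu [BBM]. The reduction to straight chains resembles the curve surgery of Hernandez and Spector [HS]. Section 4 aligns charts scale by scale, in the spirit of Reifenberg and of Cheeger and Colding [CC]. Section 6 uses Bishop's idea [B] that small holes can exhaust the volume while leaving room for rectifiable curves.

## 2. Integrating almost additive increments

Let $D:X\times X\to[0,\infty)$ be symmetric and vanish exactly on the diagonal. We do not assume the triangle inequality. An *$(r,R)$-string* is a finite sequence $(z_i)$ with $|i-j|r\le D(z_i,z_j)\le R$. It has at most $1+R/r$ terms. For $a(x,r)\geq 0$, define
$$\|a\|_{\rm s}=\sup_{R>0}\ \sum_{k\ge0}2^{-k}\sup\Big\{\sum_i a(z_i,2^{-k}R):\ (z_i)\text{ a }(2^{-k}R,R)\text{-string}\Big\}.$$
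This quantity is monotone, homogeneous and countably subadditive.

**Lemma 2.1.**

* (a) $\sup a\le\|a\|_{\rm s}$.
* (b) $\|a(\cdot,2^j\,\cdot)\|_{\rm s}\le(2j+1)\|a\|_{\rm s}$ for integers $j\ge0$.
* (c) If $a(x,r)=g(r)$, then $\|a\|_{\rm s}\le2\sup_R\sum_k g(2^{-k}R)$.
* (d) If $D$ is a metric, then $\|a\|_{\rm s}\le4[a]$.

*Proof.* For (a), take $k=0$ and a single point. A $(2^{-k}R,R)$-string has at most $2^{k+1}$ terms, which gives (c). It also gives (d), since the inner sum is at most $\sum_{j\le2^{k+1}}a^*(j)$. In (b), each term with $k<j$ is at most $2\sup a$. For $k\ge j$, split the string by residues modulo $2^j$ into $(2^{j-k}R,R)$-strings. ∎

**Theorem 2.2.** *Let $\omega:X\times X\to\mathbb R^n$ be antisymmetric and nonzero off the diagonal. Put $D=|\omega|$ and*
$$E(x,r)=r^{-1}\sup\{|\omega(x,y)+\omega(y,z)+\omega(z,x)|:\ D(x,y),D(x,z)\le r\}.$$
*If $\eta=72\|E\|_{\rm s}\le1$, there is $F:X\to\mathbb R^n$ with*
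$$|F(y)-F(x)-\omega(x,y)|\le2\sqrt n\,\eta\,D(x,y)\qquad(x,y\in X).$$

*Proof.* A *chain* is a sequence $\gamma=(x_0,\dots,x_N)$ with consecutive points distinct. Put
$$\ell(\gamma)=\sum D(x_{i-1},x_i),\qquad \Delta(\gamma)=\sum\omega(x_{i-1},x_i)-\omega(x_0,x_N).$$
Subchains consist of consecutive vertices. Call $\gamma$ *straight* if every proper subchain $\sigma$, with endpoints $a,b$, satisfies $\ell(\sigma)\le2D(a,b)$.

**Step 1: straight chains satisfy $|\Delta(\gamma)|\le\eta\ell(\gamma)$.** We use induction on the number of edges. For at most one edge, $\Delta=0$. Proper subchains of $\gamma$ are straight, so by induction they satisfy
$$\tfrac12\ell(\sigma)\le D(a,b)\le2\ell(\sigma). \tag{2.1}$$

Split $\gamma$ by removing an edge that contains its arclength midpoint. This leaves two subchains, each of at most half the length. Repeat on every piece with at least two edges, and let $\mathcal T$ be the family of chains that get split. When $\sigma$ splits into $\sigma'$ and $\sigma''$, the difference
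$$q_\sigma=\Delta(\sigma)-\Delta(\sigma')-\Delta(\sigma'')$$
is the sum of $\omega$ around a possibly degenerate quadrilateral of vertices of $\sigma$. Also $\Delta(\gamma)=\sum_{\mathcal T}q_\sigma$.

Put $R=2\ell(\gamma)$, $r_k=2^{-k}R$, and $\mathcal T_k=\{\sigma\in\mathcal T:r_k/4<\ell(\sigma)\le r_k/2\}$. For $\sigma\in\mathcal T_k$, choose an interior vertex $z_\sigma$. By (2.1), every vertex $y$ of $\sigma$ has $D(z_\sigma,y)\le r_k$. Dividing the quadrilateral into four triangles with apex $z_\sigma$ gives $|q_\sigma|\le4r_kE(z_\sigma,r_k)$.

The members of $\mathcal T_k$ do not overlap, because a descendant has at most half the length of its ancestor. Number their chosen vertices in order along $\gamma$. By (2.1),
$$(|i-j|-1)r_k/8\le D(z_i,z_j)\le R .$$
So each residue class modulo 9 is an $(r_k,R)$-string. Summing gives $|\Delta(\gamma)|\le36R\|E\|_{\rm s}=\eta\ell(\gamma)$.

**Step 2: arbitrary chains.** Fix a coordinate $m$. Give each edge the cost $c(x,y)=\omega_m(x,y)+2\eta D(x,y)$. We claim that every chain from $x$ to $y$ costs at least $\omega_m(x,y)$.

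For straight chains this follows from Step 1. Otherwise, choose a subchain $\sigma$ with $\ell(\sigma)>2D(a,b)$ and with the fewest edges. It is straight and has at least two edges. By Step 1, its cost is at least
$$\omega_m(a,b)+\eta\ell(\sigma)\ge c(a,b).$$
Replace it by one edge, or by one vertex if $a=b$. The cost does not increase, and the claim follows by induction.

Let $F_m(x)$ be the infimum of the costs of chains from a fixed base point to $x$. It is finite, and $F_m(y)-F_m(x)\le c(x,y)$. Exchanging $x$ and $y$ gives $|F_m(y)-F_m(x)-\omega_m(x,y)|\le2\eta D(x,y)$. ∎

## 3. Quasiconformal Jacobians

### Proof of Theorem A

Write $u(x;t)=u_{B(x,t)}$. Since $\|u\|_{\rm BMO}=\operatorname{osc}_u^*(1)\le\delta$, we have
$$|u(y;s)-u(x;t)|\le C\delta(1+\log(t/s))\qquad(s\le t,\ |x-y|\le t).$$
Define
$$\omega(x,y)=e^{u((x+y)/2;\,|x-y|)}(y-x),\qquad h_x(t)=te^{u(x;t)},$$
with $\omega(x,x)=0$. For small $\delta$,
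$$\tfrac12h_x(|x-y|)\le D(x,y)\le2h_x(|x-y|),\qquad h_x(t)\ge\tfrac12(t/s)^{1/2}h_x(s)\quad(s\le t). \tag{3.1}$$
The function $h_x$ is continuous, so we can choose $t=t(x,r)$ with $h_x(t)=r$. By (3.1), for $k\geq0$,
$$D(x,y)\le2^kr\ \Rightarrow\ |x-y|\le16\cdot4^kt,\qquad D(x,y)\ge r\ \Rightarrow\ |x-y|\ge t/16. \tag{3.2}$$
Let $\tau=\tau(x,r)$ be the power of 2 in $[32t,64t)$, and put
$$q_m(x,r)=\sup_{|w-x|\le\tau}\operatorname{osc}_u(w,2^{-m}\tau)\le\delta .$$

Suppose $D(x,y),D(x,z)\le r$ and $y\ne z$. Then $y,z\in B(x,16t)$. Let $w$ be their midpoint, and choose $l\ge0$ with $2^{-l-1}\tau<|y-z|\le2^{-l}\tau$. Telescoping over the balls $B(w,2^{-m}\tau)$ gives
$$|u(w;|y-z|)-u(x;t)|\le C\sum_{m\le l}q_m(x,r)\le C\delta(l+1).$$
Since $|e^v-1|\le|v|e^{|v|}$ and $\delta$ is small,
$$|\omega(y,z)-e^{u(x;t)}(z-y)|\le Cr\,2^{-l/2}\sum_{m\le l}q_m(x,r).$$
The increments $e^{u(x;t)}(z-y)$ sum to zero around a triangle. Hence
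$$E\le C\sum_{m\ge0}2^{-m/2}q_m. \tag{3.3}$$

We next show that $\|q_m\|_{\rm s}\le C\delta$, with strings taken with respect to $D$. Let $(z_i)$ be an $(r,2^kr)$-string, and write $t_i=t(z_i,r)$. By (3.2),
$$t_i/16\le|z_i-z_j|\le16\cdot4^kt_j\qquad(i\ne j).$$
So the numbers $\tau(z_i,r)$ take at most $C(k+1)$ values, and points with the same value $\tau$ are $\tau/1024$-separated in $\mathbb R^n$. The string therefore splits into at most $C(k+1)$ classes, each of which has a common $\tau$ and is $3\tau$-separated.

By the definition of $\operatorname{osc}_u^*$, each class has fewer than $j$ points with $q_m(z_i,r)>\operatorname{osc}_u^*(j)$. Taking $j=\lceil2^{k/2}\rceil$ gives
$$2^{-k}\sum_iq_m(z_i,r)\le C(k+1)2^{-k/2}\delta+2\operatorname{osc}_u^*(\lceil2^{k/2}\rceil).$$
The sum over $k$ is at most $C\delta$, as required.

By (3.3) and Theorem 2.2, there is $f$ with
$$|f(y)-f(x)-\omega(x,y)|\le C\delta|\omega(x,y)|. \tag{3.4}$$
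In particular, $|f(y)-f(x)|\approx h_x(|x-y|)$. Thus $f$ is continuous, injective and proper, so it is a homeomorphism onto $\mathbb R^n$. It satisfies the metric definition of quasiconformality. At every Lebesgue point of $u$ where $f$ is differentiable, (3.4) gives $|Df-e^uI|\le C\delta e^u$.

**Sharpness.** Let $S$ be a unit segment, and put
$$\phi_k=(1-2^k\operatorname{dist}(\cdot,S))_+,\qquad u=-\sum_{k\ge0}a_{4^k}\phi_k .$$
We have $\|\nabla\phi_k\|_n\le C2^{k/n}$ and $\operatorname{osc}_{\phi_k}(x,r)\le C\min\{2^kr,(2^kr)^{1-n}\}$. For $4^m\le j<4^{m+1}$, apply the first bound and the Poincaré inequality to the terms $k\le m$. Apply the second bound to the other terms. This gives
$$\operatorname{osc}_u^*(j)\le Ca_1(2^m/j)^{1/n}+Ca_{4^{m+1}}\le Ca_1a_j .$$
So a positive multiple of $u$ has the required bounds.

Since $\sum a_{4^k}=\infty$, we have $u\to-\infty$ uniformly near $S$. Suppose $f$ is quasiconformal with $J_f\approx e^{ntu}$. By quasisymmetry,
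$$(\operatorname{diam}f(B(x,r)))^n\lesssim\int_{B(x,r)}e^{ntu}=o(r^n)$$
uniformly for $x\in S$. Then $f$ is constant on $S$, a contradiction. ∎

### Proof of Corollary B

We use the standard embeddings and difference norms [Tr]. All the spaces in (1) and (2) embed in $\dot B^{n/P}_{P,\infty}$ for large $P>n$. We regard their elements as functions modulo constants with $\|u(\cdot+h)-u\|_P\le C|h|^{n/P}\|u\|$. For $r$-separated points $x_i$ and $B_i=B(x_i,3r)$,
$$\sum_i\frac1{|B_i|}\int_{B_i}|u-u_{B_i}|^P\le Cr^{-2n}\int_{|h|\le6r}\|u(\cdot+h)-u\|_P^P\,dh\le C\|u\|^P_{\dot B^{n/P}_{P,\infty}}. \tag{3.5}$$
Now (1.1) and Theorem A prove (1).

The spaces in (2) embed in $\dot B^{n/P}_{P,P}$ for large $P$. Let $u_j$ be the Littlewood–Paley pieces of $u$, so that $c_j=2^{jn/P}\|u_j\|_P$ belongs to $\ell^P$. Put $b=\sum_{c_j>\varepsilon}u_j$. Bernstein's inequality gives $\|b\|_\infty\le C\varepsilon^{1-P}\sum c_j^P$, while $u-b$ has norm at most $C\varepsilon$ in $\dot B^{n/P}_{P,\infty}$. Apply Theorem A to $u-b$, with $\varepsilon$ small in terms of $K$.

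The function $u=-\log|x|$ lies in $\dot B^{n/p}_{p,\infty}$, and $e^{nu}$ is not locally integrable. Finally, the $j$th Littlewood–Paley piece of $\phi_k$ is bounded by $C2^{-|j-k|}$. So $-\sum_k\phi_k/(k+1)$ lies in $\dot B^0_{\infty,q}$ for all $q>1$, and the sharpness argument applies to its positive multiples. ∎

## 4. The Reifenberg theorem

Let $X$ be a complete metric space. A $2r\alpha(x,r)$-chart on $B(x,r)$ always exists: if $\alpha(x,r)=0$, the ball is compact and a limit of charts is an isometry. Call such charts *efficient*.

**Lemma 4.1.** *Let $\Phi$ be an $\varepsilon$-chart on $B(x,r)$.*

* (a) *If $d(x,y)+s\le r$, then $\Phi-\Phi(y)$ is a $3\varepsilon$-chart on $B(y,s)$. Hence $s\alpha(y,s)\le3r\alpha(x,r)$.*
* (b) *If $\psi:B(x,r)\to\mathbb R^n$ vanishes at $x$ and changes distances by at most $\varepsilon$, then $|\psi-Q\Phi|\le C\varepsilon$ for some orthogonal matrix $Q$.*
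* (c) *Every matrix $M$ satisfies $r|M|\le\sup|M\Phi|+\varepsilon|M|$.*

*Proof.* (a) Vectors of length at most $2\varepsilon$ are approximated by the image of $y$. If $2\varepsilon<|v|\le s$, shorten $v$ by $2\varepsilon$ to get $v'$. Then $|\Phi(y)+v'|\le r$, so some $\Phi(z)$ is within $\varepsilon$ of $\Phi(y)+v'$. This point has $d(y,z)\le s$.

(b) We may assume that $\varepsilon/r$ is small. By polarization, $\langle\psi(y),\psi(z)\rangle=\langle\Phi(y),\Phi(z)\rangle+O(\varepsilon r)$. Choose $y_i$ with $|\Phi(y_i)-re_i|\le\varepsilon$. Gram–Schmidt gives $Q$ with $\psi(y_i)=rQe_i+O(\varepsilon)$. Taking $z=y_i$ in the polarization estimate proves (b).

(c) Approximate a vector of length $r$ on which $M$ attains its operator norm. ∎

**Theorem 4.2.** *Let $U=B(x_0,R)$, and put $a(x,r)=\alpha(x,r)\mathbf 1_{r\le128R}$ for $x\in U$. Suppose $\|a\|_{\rm s}\le\delta\le\delta_0$, with strings taken in $(U,d)$. Then there is a $(1+C\delta)$-bi-Lipschitz map $F:U\to\mathbb R^n$ with $F(x_0)=0$ and $F(U)\supset B(0,R/2)$.*

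*Proof.* Scale so that $R=1/2$. Let $r_k=\lambda^k$, where $\lambda=2^{-b}\le1/8$ is chosen below. Until then, constants do not depend on $\lambda$. Put $\alpha_k(x)=\alpha(x,16r_k)\le\delta$.

For $y\in U$ and $k\ge0$, fix an efficient chart on $B(y,8r_k)$. We will compose it with an orthogonal matrix to obtain a chart $\psi_{y,k}$. We measure how far the transitions are from translations by
$$m_k(x)=r_k^{-1}\sup\big\{|\psi_{y,k}(z)-\psi_{x,k}(z)+\psi_{x,k}(y)|:\ y\in U\cap B(x,4r_k),\ z\in B(x,4r_k)\big\}.$$

**Step 1: aligning the charts.** Let $\Phi_0$ be efficient on $B(x_0,16)$. By Lemma 4.1, we can choose $\psi_{y,0}=\Phi_0-\Phi_0(y)+O(\delta)$. Then $m_0\le C\delta$.

Suppose level $k$ has been chosen. Take a maximal $r_k$-separated set $\{y_i\}\subset U$. The charts show that each $B(x,4r_k)$, $x\in U$, contains at most $C$ of these points. Normalizing the functions $(2-d(\cdot,y_i)/r_k)_+$ gives a $C/r_k$-Lipschitz partition of unity $\{\chi_i\}$ on $U$. For $w\in U$, choose the orthogonal matrix in $\psi_{w,k+1}$ to minimize the uniform distance on $B(w,8r_{k+1})$ to
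$$g_w=\sum_i\chi_i(w)\big(\psi_{y_i,k}-\psi_{y_i,k}(w)\big).$$

Fix $x\in U$. Let $\Phi$ be efficient on $B(x,16r_k)$, and put $\varepsilon=\alpha_k(x)r_k$. For $y\in U\cap B(x,4r_k)$, Lemma 4.1(a),(b) gives an orthogonal $Q_y$ with
$$\psi_{y,k}=Q_y(\Phi-\Phi(y))+O(\varepsilon).$$
The definition of $m_k$ gives $|(Q_y-Q_x)\Phi|\le2m_k(x)r_k+C\varepsilon$ on $B(x,4r_k)$. By Lemma 4.1(c),
$$|Q_y-Q_x|\le\mu:=C(m_k(x)+\alpha_k(x)).$$

For $w\in U\cap B(x,4r_{k+1})$, put $S_w=\sum_i\chi_i(w)Q_{y_i}$. Then
$$g_w=S_w(\Phi-\Phi(w))+O(\varepsilon),\qquad |S_w-S_x|\le C\lambda\mu,\qquad |S_x-Q_x|\le\mu .$$
Moreover,
$$I-S_w^TS_w=\tfrac12\sum_{i,j}\chi_i(w)\chi_j(w)(Q_{y_i}-Q_{y_j})^T(Q_{y_i}-Q_{y_j}),$$
so $S_w$ is within $2\mu^2$ of an orthogonal matrix. By Lemma 4.1, the fixed chart on $B(w,8r_{k+1})$ is within $C\varepsilon$ of an orthogonal image of $\Phi-\Phi(w)$. Our minimizing choice therefore satisfies
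$$\psi_{w,k+1}=S_x(\Phi-\Phi(w))+O\big((\lambda\mu+\mu^2)r_{k+1}+\varepsilon\big). \tag{4.1}$$
The main terms cancel in the definition of $m_{k+1}(x)$. Hence
$$m_{k+1}(x)\le C_1(\lambda+m_k(x))m_k(x)+C_1\alpha_k(x)/\lambda .$$

Fix $\lambda$ with $C_1\lambda\le1/4$, and then take $\delta_0$ small. By induction $m_k\le\lambda$ for all $k$, and
$$m_{k+1}(x)\le\tfrac12m_k(x)+C\alpha_k(x). \tag{4.2}$$
Taking $w=x$ in (4.1) also gives
$$|\psi_{x,k+1}-\psi_{x,k}|\le C(m_k(x)+\alpha_k(x))r_k\quad\text{on }B(x,8r_{k+1}). \tag{4.3}$$

**Step 2: comparing distant scales.** We claim that, for all $l\ge k$,
$$|\psi_{y,l}-\psi_{y,k}|\le C(m_k(y)+\alpha_k(y))r_k\quad\text{on }B(y,8r_l). \tag{4.4}$$
Put $\varepsilon=\alpha_k(y)r_k$. For $j\ge k$, Lemma 4.1(a) gives $\alpha_j(y)\le3\varepsilon/r_j$. Then (4.2) gives $m_j(y)\le2^{k-j}m_k(y)+C\varepsilon/r_j$.

By Lemma 4.1(b), $\psi_{y,j}=P_j\psi_{y,k}+O(\varepsilon)$ on $B(y,8r_j)$, with $P_j$ orthogonal and $P_k=I$. By (4.3) and Lemma 4.1(c),
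$$|P_{j+1}-P_j|\le C\big(2^{k-j}m_k(y)+\varepsilon/r_j\big).$$
So $|P_l-I|\le\min\{2,\,C(m_k(y)+\varepsilon/r_l)\}$. Since $|\psi_{y,k}|\le8r_l+C\varepsilon$ on $B(y,8r_l)$, the claim follows.

**Step 3: integration.** Order each pair of distinct points of $U$ in one way, say $(y,z)$. Choose $l$ with $r_{l+1}<d(y,z)\le r_l$. Let $\omega(y,z)=-\omega(z,y)$ be a vector of length $d(y,z)$ nearest to $\psi_{y,l}(z)$. Thus $D=d$, and $|\omega(y,z)-\psi_{y,l}(z)|\le C\alpha_l(y)r_l$.

Given $x\in U$ and $r>0$, let $k\geq0$ be the largest integer with $r_k\ge\min(2r,1)$. Put
$$M=\delta2^{-k}+\sum_{j=0}^k2^{j-k}\alpha(x,32r_j).$$
For $y\in U\cap B(x,r)$, Lemma 4.1(a) and (4.2) give $m_k(y)+\alpha_k(y)\le CM$. Two points $y,z\in U\cap B(x,r)$ have distance at most $r_k$. So (4.4) and the definition of $m_k(x)$ yield
$$|\omega(y,z)-\psi_{x,k}(z)+\psi_{x,k}(y)|\le CMr_k .$$
Hence $E(x,r)\le CMr_k/r$. If $r>1/2$, this is at most $C\delta/r$. If $r\le1/2$, use Lemma 4.1(a) to replace each radius $32r_j$ by the number $2^ir\in[32r_j,64r_j)$. In both cases,
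$$E(x,r)\le C\delta\min(r^{1/b},r^{-1})+C\sum_{i\ge0}2^{-i/b}a(x,2^ir).$$
By Lemma 2.1(b),(c), $\|E\|_{\rm s}\le C\delta$. Theorem 2.2 gives a $(1+C\delta)$-bi-Lipschitz map $F$, which we normalize by $F(x_0)=0$.

**Step 4: the image.** Let $|v|\le R/2$. Given $x_i$, put $s_i=|v-F(x_i)|$. If $s_i>0$ and $B(x_i,s_i)\subset U$, Lemma 4.1(b) shows that $F-F(x_i)$ is within $C\delta s_i$ of an efficient chart on this ball. So there is $x_{i+1}\in B(x_i,s_i)$ with $s_{i+1}\le s_i/2$. Starting at $x_0$, all these balls stay in $U$ because $\sum s_i\le R$. By completeness, the points converge to a preimage of $v$. ∎

**Proof of Theorem C.** By Lemma 2.1(d), Theorem 4.2 applies for every $R$. In particular, balls in $X$ are compact. Let $R\to\infty$ and apply Arzelà–Ascoli. The limit is a $(1+C\delta)$-bi-Lipschitz map $X\to\mathbb R^n$, and it is onto by Step 4. ∎

## 5. Graphs and varifolds

For $\Sigma\subset\mathbb R^N$ and $x\in\Sigma$, let $\theta(x,r)$ be the least $\theta$ for which some $n$-plane $P\ni x$ has both of these properties: $\Sigma\cap B(x,r)$ lies within $\theta r$ of $P$, and $P\cap B(x,r)$ lies within $\theta r$ of $\Sigma$. Using the projection onto $P$ as a chart gives $\alpha\le2\theta$.

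### Proof of Corollary D

Write $\hat x=(x,A(x))$. For $B=B(w,3r)$, put
$$m=(\nabla A)_B,\quad M_w=\sqrt{1+|m|^2},\quad \nu_w=\frac{(-m,1)}{M_w},\quad \varepsilon_w^p=\frac1{|B|}\int_B|\nabla A-m|^p .$$
For $x\in B(w,r)$, Morrey's inequality gives
$$t-A(y)=M_w\langle(y,t)-\hat x,\nu_w\rangle+O(\varepsilon_wr)\qquad(y\in B,\ t\in\mathbb R). \tag{5.1}$$
Let $P$ be the plane through $\hat x$ normal to $\nu_w$. By (5.1), the graph over $B$ lies within $C\varepsilon_wr/M_w$ of $P$. Also, $t-A(y)$ vanishes somewhere on every normal segment of length $C\varepsilon_wr/M_w$ centered in $P\cap B(\hat x,r)$, by the intermediate value theorem. Hence $\theta(\hat x,r)\le C\varepsilon_w/M_w$.

The graph over $B(w,r)$ lies in a cylinder of height $CM_wr$, so it contains at most $CM_w$ points of any $r$-separated family $\{\hat x_i\}$. Let $w$ range over a maximal $r$-separated subset of $\mathbb R^n$. By (3.5),
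$$\sum_i\theta(\hat x_i,r)^p\le C\sum_wM_w^{1-p}\varepsilon_w^p\le C\delta^p .$$
Now apply (1.1) and Theorem C.

If $A\in W^{2,n}_{\rm loc}$, replace it by $L+\zeta(A-L)$. Here $L$ is its affine approximation on a small ball, and $\zeta$ is a cutoff equal to 1 on half that ball. By the Poincaré inequality, the new Hessian has arbitrarily small $L^n$ norm. Then use $\dot W^{1,n}\subset\dot B^{n/p}_{p,\infty}$. ∎

### Proof of Theorem E

Steps 1 and 2 follow the standard scheme of Allard's proof. We include them because the exponent is critical. Write $h(x,r)$ for the $L^n(\mu)$ norm of $H$ on $B(x,r)\cap\mathbb B$, and $T_y$ for the projection onto the tangent plane at $y$.

We use Allard's compactness theorem for integral varifolds and his regularity theorem for stationary varifolds [A]. We also use two standard estimates, for $x\in\Sigma$ and $B(x,r)\subset\mathbb B$.

* **(V1)** If $\varepsilon$ is small, then $\mu(B(x,r))\ge cr^n$ [A, 8.3].
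* **(V2)** For any affine $n$-plane $P$, with $T$ the projection onto its direction [Si, §22],
$$\int_{B(x,r/2)}|T_y-T|^2d\mu\le C\int_{B(x,r)}\big(r^{-2}\operatorname{dist}(y,P)^2+r^2|H|^2\big)d\mu .$$

**Step 1: flatness at all small scales.** Put $\Theta(x,r)=\mu(B(x,r))/(v_nr^n)$. Choose $\kappa<1/2$ so that Allard's regularity theorem applies to every stationary integral varifold in $\mathbb B$ with 0 in its support and mass at most $(1+2\kappa)v_n$. In a fixed smaller ball, these varifolds are multiplicity one graphs with uniform $C^2$ bounds. Given $\tau>0$, there is therefore a small $\sigma>0$ such that they satisfy $\Theta(0,s)\le1+\kappa$ and $\theta(0,s)\le\tau/4$ for $s\le2\sigma$.

By (V1), varifold convergence implies local Hausdorff convergence of supports. Compactness thus gives the following for small $\varepsilon$: if $\Theta(x,r)\le1+2\kappa$, then $\Theta(x,s)\le1+2\kappa$ and $\theta(x,s)\le\tau$ for $\sigma^2r\le s\le\sigma r$. The hypothesis holds for $x$ near 0 and $r$ near 1. Iterating, we find $r_0=r_0(\tau)>0$ with
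$$\Theta(x,r)\le1+2\kappa,\quad\theta(x,r)\le\tau\qquad(x\in\Sigma\cap B(0,100r_0),\ r\le100r_0). \tag{5.2}$$
In particular, $\mu=\mathcal H^n|_\Sigma$ in this region.

From now on, $x\in\Sigma\cap B(0,r_0)$, $r\le r_0$, and $\tau$ is small. Reifenberg's theorem [DT, Theorem 1.1] identifies $\Sigma$ in $B(x,r)$ with the image of a plane under a homeomorphism that moves points by at most $r/100$. A degree argument then gives:

* **(V3)** If $\Sigma\cap B(x,r)$ lies within $r/100$ of an $n$-plane $P$, its projection onto $P$ covers $P\cap B(\pi_Px,r/2)$.

Define
$$\beta(x,r)^2=\min_P\ r^{-n-2}\int_{B(x,r)}\operatorname{dist}(y,P)^2d\mu\le C\tau^2,\qquad \gamma=\frac2{n+2}.$$
By (V1), $\Sigma\cap B(x,3r/4)$ lies within $C\beta(x,r)^\gamma r$ of a minimizing plane. With (V3), this gives
$$\theta(x,r/4)\le C\beta(x,r)^\gamma. \tag{5.3}$$

**Step 2: decay.** There are $\lambda=2^{-b}$ and $K$, depending only on $n,N$, such that for small $\tau$,
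$$\beta(x,\lambda r)\le\tfrac12\beta(x,r)+Kh(x,r). \tag{5.4}$$
Fix a small $\lambda$, and suppose that (5.4) fails along a sequence with $\tau\to0$ and $K\to\infty$. Scale to $r=1$, and write $\beta=\beta(x,1)$ and $h=h(x,1)$. Then $0<\beta\to0$ and $h/\beta\to0$. Take the minimizing plane to be $\mathbb R^n\times\{0\}$, with projection $T$ and $Tx=0$. By (V2), $\int_{B(x,1/2)}|T_y-T|^2d\mu\le C\beta^2$.

For a small constant $c_1$, let $G$ be the set of $y\in\Sigma\cap B(x,1/4)$ with
$$\int_{B(y,s)}|T_z-T|^2d\mu\le c_1s^n\quad\text{for all }s\le1/4 .$$
Vitali's covering lemma and (5.2) give $\mu(B(x,1/4)\setminus G)\le C\beta^2$. For $y\in G$ and $s\le1/2$, (V1) and (V2) show that the plane defining $\theta(y,s)$ makes an angle at most $C\sqrt{c_1}+o(1)$ with $\mathbb R^n$. So $G$ lies in the graph of a $C$-Lipschitz map $g:\mathbb R^n\to\mathbb R^{N-n}$ with $\sup|g|\to0$.

Let $\Omega$ be the open $n$-ball of radius $1/8$. By (V3), $|\Omega\setminus T(G)|\le C\beta^2$. Hence $\int_\Omega(|g|^2+|\nabla g|^2)\le C\beta^2$. Test the first variation with $\zeta(Ty)e_{n+j}$, where $\zeta\in C_c^\infty(\Omega)$, cut off in the vertical directions away from $\Sigma$. The area formula gives
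$$\Big|\int_\Omega\nabla g_j\cdot\nabla\zeta\Big|\le C_\zeta(\beta^2+h)=o(\beta).$$
So a subsequence of $g/\beta$ converges in $L^2(\Omega)$ to a harmonic map $v$ with $\|v\|_2\le C$.

Let $L$ be the affine Taylor polynomial of $v$ at 0. Use the graph of $\beta L$ as a competitor for $\beta(x,\lambda)$. The set $G$ contributes at most $(C\lambda^{n+4}+o(1))\beta^2$ to the integral. Its complement contributes $o(\beta^2)$, since it has measure at most $C\beta^2$ and the heights tend to zero. Thus $\beta(x,\lambda)\le(C\lambda+o(1))\beta$. This is a contradiction if $C\lambda<1/2$.

**Step 3: conclusion.** Iterating (5.4) and using (5.3), we obtain, for $r\le r_0/4$,
$$\theta(x,r)\le C\tau^\gamma(r/r_0)^{\gamma/b}+C\sum_{j\ge1}2^{-j\gamma}h(x,2^{bj+2}r)^\gamma .$$
For $r$-separated points, $\sum_i h(x_i,r)^n\le C\varepsilon^n$. So $[h^\gamma]\le C\varepsilon^\gamma$ by (1.1). Lemma 2.1 now gives
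$$\|\theta\,\mathbf 1_{r\le r_0/4}\|_{\rm s}\le C(\tau^\gamma+\varepsilon^\gamma)\quad\text{on }\Sigma\cap B(0,r_0).$$
Choose $\tau$ and then $\varepsilon$ small in terms of $\eta$. Apply Theorem 4.2 to $X=\Sigma\cap B(0,1/2)$ with $R=\rho=r_0/512$. ∎

## 6. Chord-arc surfaces without bi-Lipschitz parametrizations

Holes of relative radius $\varepsilon$ remove a fraction of order $\varepsilon^n$ of the volume. The next lemma shows that a curve can avoid them at a relative cost of order $\varepsilon^{n+1}$ in length. For $n=2$, this is the mechanism of [B].

**Lemma 6.1.** *Let $Z_j\subset\mathbb R^n$ be $t_j$-separated, where $t_{j+1}\le4^{-j}t_j$. Let $\varepsilon_j\ge2^{-j}$ satisfy $\sum\varepsilon_j^{n+1}<\infty$. Then every segment can be uniformly approximated by rectifiable curves $\gamma$ with $\operatorname{dist}(\gamma,Z_j)\ge\varepsilon_jt_j/2$ for all large $j$.*

*Proof.* Consider a polygonal path of length $\ell$ with $m$ edges, a $t$-separated set $Z$, and $\varepsilon\le1/20$. Put $\Lambda=\ell+mt$.

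First move each vertex by at most $t/2$, so that its distance to $Z$ is at least $t/2$. The length is now at most $\Lambda$. Next translate the path by a uniformly random vector in $B(0,t/8)$. An edge of length $l$ has at most $C(1+l/t)$ points of $Z$ within distance $t$. Each of these ends up within $\varepsilon t$ of the edge with probability at most $C\varepsilon^{n-1}$. So some translation produces at most $C\varepsilon^{n-1}\Lambda/t$ such pairs of an edge and a point $z$.

For each pair, the edge crosses $B(z,t/4)$ in a full chord. Replace the chord by two segments through the point at distance $2\varepsilon t$ from $z$ in the direction of the chord's midpoint. If the midpoint is $z$, use any direction perpendicular to the chord. The detour stays at distance at least $\varepsilon t$ from $Z$. It adds at most $20\varepsilon^2t$ to the length, and it adds three edges.

The resulting path has distance at least $\varepsilon t$ from $Z$ and is uniformly within $t$ of the original path. Its length is at most $(1+C\varepsilon^{n+1})\Lambda$, and it has at most $C\Lambda/t$ edges.

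Start with the segment and apply this procedure for $j=J,J+1,\dots$, with $J$ large. The corresponding quantities satisfy
$$\Lambda_{j+1}\le(1+C\varepsilon_j^{n+1}+C4^{-j})\Lambda_j,$$
so they stay bounded. The paths converge uniformly to a rectifiable curve within $2t_J$ of the segment. After step $j$, the total displacement is at most $2t_{j+1}\le\varepsilon_jt_j/2$. ∎

### Proof of Theorem F

**Construction.** We may assume that $\delta$ is small. Divide the positive integers into consecutive blocks $I_1,I_2,\dots$ with $\#I_k=k2^{kn}$. We choose powers of two $r_k$ and $s_j$ inductively, starting with $r_0=1$.

Given $r_{k-1}$, choose $s_j\le r_{k-1}$ for $j\in I_k$, so that the whole sequence satisfies $s_{j+1}\le4^{-j}s_j$. Put
$$Y_k=\bigcup_{j\in I_k}\big(s_j\mathbb Z^n+[0,2^{-k}s_j]^n\big),$$
$$K_k=\{x\in B(0,1):\ \operatorname{dist}(x,s_j\mathbb Z^n)\ge2\sqrt n\,2^{-k}s_j\ \text{ for all }j\in I_k\}.$$
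These closed sets are disjoint. For $j\in I_k$, the number $2^{-k}s_j$ is an integer multiple of $s_{j+1}$. Hence, in each dyadic cube of side $r_{k-1}$, the complement of $Y_k$ has relative measure $(1-2^{-kn})^{\#I_k}\le e^{-k}$.

Choose a smooth $\chi_k:\mathbb R^n\to[0,1]$ supported in $B(0,2)$, equal to 0 on $Y_k$ and to 1 on $K_k$. Then choose $r_k\le2^{-k}\min_{j\in I_k}s_j$ so small that $r_k|\nabla\chi_k|\le1$ and $r_k^2|\nabla^2\chi_k|\le1$. Define
$$A_k(x)=k^{-1/2}r_k\,\chi_k(x)\sin(x_1/r_k),\qquad A=c\delta\sum_kA_k .$$
The series converges uniformly and in $W^{1,1}$.

**Oscillation.** We have $|\nabla A_k|\le2k^{-1/2}$ and $|\nabla^2A_k|\le Ck^{-1/2}/r_k$. Also $\nabla A_k=0$ a.e. on $Y_k$, so the mean of $|\nabla A_k|$ on any ball of radius at least $r_{k-1}$ is at most $Ce^{-k}$. For $r_k<r\le r_{k-1}$, it follows that
$$\sum_i\operatorname{osc}_{\nabla A_i}(x,r)\le C\sum_{i<k}i^{-1/2}\frac r{r_i}+Ck^{-1/2}+C\sum_{i>k}e^{-i}\le Ck^{-1/2}.$$
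For $r>1$, the sum is at most $C$. Thus $\nabla A\in\mathrm{VMO}$. For a suitable $c$, the gradients of $A$ and of all its partial sums have BMO norm at most $\delta$.

**The chord-arc constant.** Consider $A$ or one of its partial sums. Use (5.1) with $w=x$ and $p=2n$. The John–Nirenberg inequality gives $\varepsilon_w\le C\delta$. The argument after (5.1) shows that the graph in $B(\hat x,r)$ lies within $C\delta r$ of $P$, and that its projection covers $P\cap B(\hat x,r/2)$. So this part of the graph has area at least $r^n/C$. Moreover,
$$|\nu-\nu_w|\sqrt{1+|\nabla A|^2}\le2|\nabla A-m| .$$
Hence the mean of $|\nu-\nu_w|$ over this part is at most $C\delta$. Both chord-arc conditions follow, with constant $C\delta$.

**No embedding.** Let $j\in I_k$ and $|x-z|\le2\sqrt n\,2^{-k}s_j$. The sum $\sum_{i\le k}A_i$ is $2k$-Lipschitz, and $|\sum_{i>k}A_i|\le r_k$. Therefore
$$|\hat x-\hat z|\le C_2\,k2^{-k}s_j, \tag{6.1}$$
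with $C_2\geq1$.

Suppose that $G$ is an $L$-bi-Lipschitz embedding of an open ball $\Omega\subset\mathbb R^n$ into the graph over $B(0,1)$. Write $G=(g,A\circ g)$. The map $g$ is injective and $L$-Lipschitz, and $g(\Omega)$ is open by invariance of domain. The sets $Z_j=g^{-1}(s_j\mathbb Z^n)$ are $t_j$-separated, where $t_j=s_j/L$.

For $j\in I_k$, put $\varepsilon_j=3C_2L^2k2^{-k}\ge2^{-j}$. Then
$$\sum_j\varepsilon_j^{n+1}=(3C_2L^2)^{n+1}\sum_kk^{n+2}2^{-k}<\infty .$$
Choose a segment in $\Omega$ at whose endpoints the first coordinate $g_1$ takes different values. Lemma 6.1 gives a rectifiable curve $\gamma\subset\Omega$ with the same property, and with $\operatorname{dist}(\gamma,Z_j)\ge\varepsilon_jt_j/2$ for large $j$.

We claim that $g(\gamma)\subset K_k$ for all large $k$. Otherwise, some $x\in g(\gamma)$ is within $2\sqrt n\,2^{-k}s_j$ of a point $z\in s_j\mathbb Z^n$, with $j\in I_k$. For large $k$ we have $z\in g(\Omega)$, because $g(\gamma)$ is compact. Then (6.1) gives
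$$\operatorname{dist}(\gamma,Z_j)\le LC_2k2^{-k}s_j=\varepsilon_jt_j/3,$$
a contradiction.

So, for some $k_0$, the function $A$ agrees on $g(\gamma)$ with a smooth function plus $c\delta W(x_1)$, where
$$W(t)=\sum_{k\ge k_0}k^{-1/2}r_k\sin(t/r_k).$$
Since $G\circ\gamma$ is rectifiable, $W\circ g_1\circ\gamma$ has bounded variation. Using the first times at which $g_1\circ\gamma$ reaches given values, we see that $W$ has bounded variation on a nondegenerate interval.

Increase $k_0$ until the period of $W$ is shorter than that interval. Then $W'$ is a finite measure on the circle, with lacunary Fourier series $\sum_{k\ge k_0}k^{-1/2}\cos(t/r_k)$. Its Fejér means are bounded in $L^1$. For lacunary polynomials the $L^1$ and $L^2$ norms are comparable [Z, Chapter V, §8]. This forces $\sum1/k<\infty$, a contradiction.

**Smooth examples.** Suppose that the graphs of all the partial sums were $L$-bi-Lipschitz images of $\mathbb R^n$. Normalize the parametrizations to send 0 to the point above 0. By Arzelà–Ascoli, a subsequence converges to a bi-Lipschitz embedding of $\mathbb R^n$ into the graph of $A$. Its restriction to a small ball about 0 contradicts what we have just proved. ∎
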